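\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\newtheorem{rem}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\AGL}{AGL}
\DeclareMathOperator{\pos}{pos}
\newcommand{\case}[2]{\par\medskip\noindent\textbf{Case #1.} \emph{#2}}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1.} \emph{#2}}

\title{Hamiltonian cycles in vertex-transitive graphs\\ of almost every odd order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that if $n$ is an odd integer outside a set of density zero, then every connected vertex-transitive graph with $n$ vertices has a hamiltonian cycle. Thus, the conjectures of Lov\'asz and Thomassen hold for almost all odd orders, with no assumption on the valency or on the automorphism group. The orders that are covered are described by explicit arithmetic conditions.
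\end{abstract}

\section{Introduction}

\begin{defn}
A graph is \emph{vertex-transitive} if its automorphism group has only one orbit on vertices. A statement holds for \emph{almost all} odd $n$ if the number of odd $n\le x$ for which it fails is $o(x)$.
\end{defn}

Lov\'asz asked in 1969 whether every finite, connected, vertex-transitive graph has a hamiltonian path, and Thomassen conjectured that all but finitely many have a hamiltonian cycle. A long-standing approach is to settle all graphs of a given order by exploiting the prime factorization of that order. For Cayley graphs, Kutnar, Maru\v si\v c, Morris, Morris, and \v Sparl \cite{KMMMS} did this for the order $pqr$, and for $kp$, $kpq$, $kp^2$, and $kp^3$ with small $k$. Later additions include $kp$ with $k<48$ \cite{MW} and $pqrs$ \cite{LMM}. For general vertex-transitive graphs, the order $pq$ was finished in \cite{DKM}, and Witte's theorem on prime powers \cite{Witte} has only just been extended beyond Cayley graphs \cite{MMM}.

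These families of orders have density zero. As far as we know, no set of orders of positive density appears in the literature. We prove:

\begin{thm}\label{Main}
For almost all odd $n$, every connected vertex-transitive graph of order $n$ has a hamiltonian cycle.
\end{thm}

This is deduced from a criterion that depends only on the arithmetic of $n$. Let $\Omega(n)$ be the number of prime factors of $n$, counted with multiplicity. Call an odd number $d$ \emph{exceptional} if some nonabelian simple group other than $A_d$ has a maximal subgroup of index $d$.

\begin{thm}\label{Explicit}
There is an absolute constant $c_0$ with the following property. Let $n=kM$ be odd, let $Y\ge2$, and put $W=2k\,\Omega(n)\,Y^{\Omega(k)}$. Suppose
\begin{enumerate}
\item\label{H1} $M$ is square-free, and its prime factors are larger than both $Y$ and $20k^2\Omega(n)$,
\item\label{H2} if $r\mid n$ and $q\mid M$ are primes, then no power of $r$ that divides $q-1$ is larger than $Y$,
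\item\label{H3} no exceptional divisor of $n$ is larger than $Y$, and
\item\label{H4} $M$ has a prime factor $p$ with $\gcd(p-1,k)=1$ and $\log p\ge W^{c_0}$.
\end{enumerate}
Then every connected vertex-transitive graph of order $n$ has a hamiltonian cycle.
\end{thm}

\begin{rem}
The known results that apply to arbitrary orders are of a different nature. Large connected vertex-transitive graphs of linear valency are hamiltonian \cite{CHM}, as are large connected Cayley graphs of valency at least $n^{1-c}$ \cite{BDMP}. Ma and Zhao \cite{MZ} found a cycle of linear length in every connected vertex-transitive graph. Han, Yang, and Zhou \cite{HYZ} showed that almost all vertex-transitive \emph{graphs} are hamiltonian, because almost all of them are dense. Theorem~\ref{Main} discards some orders, but no connected graph of any remaining order.
\end{rem}

We do not settle the even orders. Oddness is used at many points, most seriously in Lemma~\ref{Zigzag}, and we do not see how to remove it. Also, the proof of Theorem~\ref{Main} relies on the classification of finite simple groups, through Lemma~\ref{Sparse}.

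\subsection*{Outline of the paper.}
After the preliminaries in \S\ref{Prelim}, the relevant groups are studied in \S\ref{GroupSect}. The proof of Theorem~\ref{Explicit} occupies \S\S\ref{TwinSect}--\ref{OneSect}, and Theorem~\ref{Main} is derived from it in \S\ref{NumberSect}.

\section{Preliminaries}\label{Prelim}

\begin{notation}
Until \S\ref{NumberSect}, the hypotheses of Theorem~\ref{Explicit} are in force, and:
\begin{itemize}
\item $X$ is a connected vertex-transitive graph of order $n$, with vertex set $V$.
\item $G$ is a transitive subgroup of $\Aut X$ with no proper transitive subgroup.
\item $\pi$ is the set of prime factors of $M$, and $\Omega=\Omega(n)$. By (\ref{H1}) and (\ref{H2}), we have $r\nmid q-1$ for all $q,r\in\pi$.
\item A quantity is \emph{small} if it is at most $W^{O(1)}$, and \emph{moderate} if it is at most $\exp(W^{O(1)})$. The implied constants are absolute, and $c_0$ is chosen last, so $p^{1/\Omega}$ exceeds every moderate quantity that arises.
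\end{itemize}
\end{notation}

\subsection{Outline of the proof of Theorem~\ref{Explicit}}

A group of typical order has a cyclic normal Hall subgroup of very small index (see \cite{DW}). This is not available to us, because we control only the degree of $G$, not its order. We proceed as follows.
\begin{enumerate}
\item The group $G$ is $\pi$-solvable (Proposition~\ref{PiSolv}).
\item If a prime in $\pi$ divides the order of a vertex stabilizer, see Proposition~\ref{Twins}.
\item Otherwise, $G$ has a semiregular cyclic subgroup of order $M$, which need not be normal, and a homomorphism onto $\Z_p$. The homomorphism singles out certain ``forward'' arcs (\S\ref{SetupSect}), which provide a $2$-factor with very long cycles in a suitable quotient of $X$.
\begin{enumerate}
\item If several forward arcs leave each vertex of the quotient, see Proposition~\ref{Several}.
\item If there is only one, see Proposition~\ref{One}.
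\end{enumerate}
\end{enumerate}
In (a) and (b), the long cycles are merged by local changes. A local change may scramble many nearby strands, but there is room to repeat it until the scrambling cancels.

\subsection{Factor Group Lemma}

Let $N$ be a cyclic group, written additively, that acts semiregularly on $X$. An oriented cycle in the quotient multigraph $X/N$ lifts to a walk whose ends differ by an element of $N$, called its \emph{voltage}. If a hamiltonian cycle of $X/N$ has a voltage that generates $N$, then its preimage is a hamiltonian cycle of $X$. This is the Factor Group Lemma (cf.\ \cite[\S2.3]{KMMMS}). We use it in the following form.

\begin{lem}\label{FGL}
Suppose $|N|$ divides $M$, and $\delta_1,\dots,\delta_s$ generate $N$. Suppose there is some $\delta_0\in N$, such that $\delta_0+\sum j_i\delta_i$ is the voltage of a hamiltonian cycle of $X/N$ for all $j_1,\dots,j_s\in\{0,\dots,\Omega\}$. Then $X$ has a hamiltonian cycle.
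\end{lem}

\begin{proof}
Choose the $j_i$ at random. Each of the at most $\Omega$ primes $q$ dividing $|N|$ is larger than $\Omega$, so the $q$-component of the voltage vanishes with probability at most $1/(\Omega+1)$.
\end{proof}

\subsection{Switches}\label{SwitchSect}

Consider a graph whose vertices are partitioned into two-way infinite directed paths. We call these paths \emph{lines}, and call their edges \emph{rails}. Assume there is a real-valued \emph{height} function that increases by $1$ along each rail, and an automorphism $\zeta$ that moves every vertex $T$ steps up its own line.

\begin{defn}
Choose finitely many lines and an interval of heights; this determines a segment of each chosen line. A \emph{patch} replaces these segments by disjoint paths that cover the same vertices and have the same set of ends. Its \emph{width} is the number of lines, and its \emph{length} is the length of the interval.

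Let $A$ and $B$ be unordered pairs of lines. A \emph{move from $A$ to $B$} is a patch in which
\begin{itemize}
\item one path joins the two lower ends of $A$,
\item one path joins the two upper ends of $B$, and
\item for $x\notin A$, the lower end of $x$ is joined to the upper end of some line $f(x)$.
\end{itemize}
We call $f$ the \emph{map} of the move, and let it fix all lines outside the patch. Two pairs are \emph{adjacent} if they share exactly one line. For adjacent $A$ and $B$, let $\iota_{AB}$ send the line in $B\setminus A$ to the line in $A\setminus B$, and fix all lines outside $A\cup B$. A \emph{$3$-switch} from $A$ to $B$ is a move with map $\iota_{AB}$. A \emph{$2$-switch} on $A$ is a move from $A$ to $A$ whose map is the identity.
\end{defn}

Patches can be composed: translate the second by a power of $\zeta$ so that it lies above the first, and fill in with unchanged rails. If we compose a move from $A$ to $B$ and a move from $A'$ to $B'$, with maps $f$ and $f'$, and $B$ is adjacent to $A'$, then no cycle is formed. The result is a move from $A$ to $B'$ with map
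\begin{equation}\label{Compose}
f'\circ\iota_{BA'}\circ f .
\end{equation}
(This is the usual multiplication of Brauer diagrams.) Note that $\iota_{BA}=\iota_{AB}^{-1}$.

Our lines will cover the cycles of a $2$-factor of a finite graph. A $2$-switch on two different cycles merges them. A $3$-switch on three different cycles also merges them, and the middle one is then traversed in the direction opposite to the other two.

\begin{lem}\label{Repeat}
If $A$ is adjacent to $B$, then the composition of $\ell!$ copies of any move from $A$ to $B$ of width $\ell$ is a $3$-switch.
\end{lem}

\begin{proof}
By \eqref{Compose}, its map is $\iota_{AB}(\iota_{BA}f)^{\ell!}$, and $\iota_{BA}f$ is a permutation of fewer than $\ell$ lines.
\end{proof}

\begin{lem}\label{OddCycle}
Let $\Sigma$ be a connected non-bipartite graph whose vertices are $m$ of the lines. If there is a $3$-switch for every ordered pair of adjacent edges of $\Sigma$, then every edge of $\Sigma$ has a $2$-switch that is composed of $O(m^2)$ of these.
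\end{lem}

\begin{proof}
A walk $A_1,\dots,A_{2j}$ with an odd number of steps in the line graph of $\Sigma$ yields a move: compose the $3$-switches from $A_{2i-1}$ to $A_{2i}$. Its map is the product of all the $\iota_{A_iA_{i+1}}$. Let $\Sigma$ have a cycle of odd length $\ell$. Walking once around its edges preserves the cyclic order of the $\ell-2$ lines that are off the initial edge. So walking around $\ell-2$ times gives the identity, in an odd number of steps. Go from the given edge to the cycle, do this, and return by the same route.
\end{proof}

\subsection{Some facts from group theory}

We freely use the Frattini argument, and the existence and conjugacy of Hall $\pi$-subgroups in $\pi$-solvable groups \cite[Chap.~6]{Gor}. We also need two deeper results.

\begin{thm}[Cameron--Neumann--Teague \cite{CNT}]\label{CNT}
The number of $d\le x$ for which there is a primitive group of degree $d$ other than $A_d$ and $S_d$ is twice the number of primes up to $x$, plus $O(\sqrt x)$.
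\end{thm}

\begin{thm}[Guralnick \cite{Gur}]\label{Gur}
An exceptional prime is $11$, $23$, or $(r^j-1)/(r-1)$ for some prime power $r$ and some $j\ge2$.
\end{thm}

\begin{lem}\label{Sparse}
There are $O(\sqrt x)$ exceptional numbers up to $x$.
\end{lem}

\begin{proof}
For each prime $q\ge5$, Theorem~\ref{CNT} counts both $q$ and $q+1$ (because of $\Z_q$ and $\mathrm{PSL}(2,q)$). So it counts only $O(\sqrt x)$ odd composite numbers. Theorem~\ref{Gur} handles the primes, since $r$ must be even if $j=2$.
\end{proof}

\section{Minimal transitive groups}\label{GroupSect}

\begin{prop}\label{PiSolv}
The group $G$ is $\pi$-solvable.
\end{prop}

\begin{proof}
Suppose $K/K'=S_1\times\dots\times S_r$ is a nonabelian chief factor, with $S_i\cong S$ simple, and some $q\in\pi$ divides $|S|$. Let $\overline G=G/K'$ act on the orbits of $K'$. No proper subgroup of $\overline G$ is transitive. Put $\overline K=K/K'$, let $L$ be a point stabilizer in $\overline K$, and let $L_i$ be its projection to $S_i$. The index of $L$ divides $n$, so $L$ contains a Sylow $2$-subgroup of $\overline K$. Hence $L\cap S_i\ne1$, so $L_i=S_i$ implies $S_i\le L$.

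If $L=\overline K$, then the Frattini argument shows that the normalizer of this Sylow subgroup is a proper transitive subgroup of $\overline G$. So some $L_i$, say $L_1$, lies in a maximal subgroup of $S_i$. The index $d$ of that subgroup divides $n$, and $d\ge q>\max(Y,20k)$. By (\ref{H3}), $S\cong A_d$. Since $d>k$, some prime of $\pi$ divides $d$, so $d$ is not a square and $d^2\nmid n$. Any other proper $L_i$ would also have index divisible by $d$, and $\prod|S_i:L_i|$ divides $n$. Therefore $L=L_1\times S_2\times\dots\times S_r$, with $L_1\le A_{d-1}$. A maximal subgroup of odd index in $A_{d-1}$ has an exceptional index that is at least $d$, so (\ref{H3}) implies $L_1=A_{d-1}$.

Thus $\overline K$ acts on each of its orbits as $A_d$ in its natural action. Let $D\le A_d$ be generated by a $d$-cycle. Then $D^r$ has the same orbits as $\overline K$. The sign of multiplication by a unit $j$ on $\Z_d$ is the Jacobi symbol $(j/d)$, and $d$ is not a square, so an odd permutation normalizes $D$. Hence $\Aut A_d$ preserves the conjugacy class of $D$ in $A_d$. By the Frattini argument, the normalizer of $D^r$ is a proper transitive subgroup of $\overline G$. This is a contradiction.
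\end{proof}

\begin{cor}\label{Hall}
The group $G$ has a solvable Hall $\pi$-subgroup $H$, and every orbit of $H$ has length $M$.
\end{cor}

\begin{proof}
The length of an orbit is a $\pi$-number and a multiple of $M$. It is at most $kM$, and all primes in $\pi$ are larger than $k$.
\end{proof}

\section{Graphs whose stabilizers involve a large prime}\label{TwinSect}

The second part of the following lemma is an intransitive version of a theorem of Dobson \cite{Dob} on circulant graphs.

\begin{lem}\label{Closure}
\begin{enumerate}
\item For $q\in\pi$, the orbits of any $q$-subgroup of $H$ have length $1$ or $q$.
\item There is a semiregular cyclic group $C$ of order $M$ on $V$ that preserves every $H$-invariant binary relation.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We show by induction that, in a transitive solvable $\pi$-group of degree $d\mid M$, the orbit lengths of a $q$-subgroup divide $\gcd(q,d)$. The orbits of a minimal normal subgroup are blocks of some prime size $r$. The stabilizer of a block induces a $\pi$-subgroup of $\AGL(1,r)$ on it, and this must be $\Z_r$. Now apply the induction hypothesis to the action on the blocks.

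(2) Among the solvable $\pi$-groups that have the same orbits as $H$ and preserve all $H$-invariant binary relations, let $J$ have the least order. Let $Q$ be a normal $q$-subgroup of $J$. Its orbits have length $1$ or $q$, so it is elementary abelian. For each point stabilizer $U\ne Q$ in $Q$, choose a generator $g_U$ of $Q/U$. Since $\gcd(|J|,q-1)=1$, this choice can be made invariant under conjugation by $J$. Let $u_Q$ act as $g_U$ on the points with stabilizer $U$, and fix the fixed points of $Q$. Then $u_Q$ commutes with $J$, and has the same orbits as $Q$. On any two points it agrees with an element of $Q$, because $Q$ maps onto $Q/U\times Q/U'$ when $U\ne U'$. So it preserves the relations.

Suppose $J$ is not nilpotent. By Gasch\"utz's theorem, the Fitting subgroup of $J/\Phi(J)$ is self-centralizing, and is a product of complemented minimal normal subgroups. One of these, a $q$-group, is noncentral, so its order is at least $q^2$. Hence $J=QJ_1$, with $Q=O_q(J)$ and $|J:J_1|\ge q^2$. Then $\langle u_Q\rangle J_1$ contradicts the choice of $J$. So $J$ is nilpotent, hence abelian. Let $C$ be generated by the $u_Q$, as $Q$ ranges over the Sylow subgroups of $J$.
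\end{proof}

\begin{prop}\label{Twins}
If some $q\in\pi$ divides the order of a vertex stabilizer in $G$, then $X$ has a hamiltonian cycle.
\end{prop}

\begin{proof}
Let $Q\le H$ be a Sylow $q$-subgroup of $G$. By Lemma~\ref{Closure}(1), all of its orbits have length $q$.

We claim that the relation $Q_u=Q_v$ on $V$ is $G$-invariant. There is a chief factor $K/K'$ of $G$ that is a $q$-group, such that each $K$-orbit consists of $q$ orbits of $K'$. These are permuted transitively by $Q\cap K$. So each $Q$-orbit lies in one $K$-orbit, and meets each of its $K'$-orbits once. The kernel of the action of $G$ on the $K$-orbits therefore contains $Q$. It acts on the $K'$-orbits as a subgroup of a power of $\AGL(1,q)$, which has a normal Sylow $q$-subgroup. Thus, in the action on the $K'$-orbits, the image of $Q$ is faithful and normal. Since $Q_v$ is the stabilizer of $K'v$, the claim follows.

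Let $E$ be the spanning subgraph formed by the edges $uv$ with $Q_u\ne Q_v$. It has edges, because $X$ is connected and $Q_v\ne1$. If $uv\in E$, then $Qu$ is completely joined to $Qv$ in $E$; the $Q$-orbit of any other edge is a matching of size $q$. Say that vertices with the same $E$-neighborhood are in the same \emph{class}. The classes are unions of $Q$-orbits, and have a common size $s\ge q$. Let $\overline E$ be the quotient of $E$ by the classes. Each component of $\overline E$ is vertex-transitive of odd order, so it has a matching that misses only one prescribed vertex \cite[Thm.~3.5.1]{GR}.

Take $C$ from Lemma~\ref{Closure}(2), and let $\kappa=2k\Omega$. Note that:
\begin{itemize}
\item If the parts of a $G$-invariant partition have size $k'M'$, with $k'\mid k$ and $M'\mid M$, then the stabilizer in $C$ of each part has order $M'$. (Its order divides $M'$ and is at least $M'/k$.)
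\item If $C$ has at most $k$ orbits on the vertices of a graph, then some $\kappa$ or fewer orbits of edges form a subgraph with the same components. (Start with a spanning forest of the quotient. Each further orbit that is needed enlarges the stabilizer of a component.)
\end{itemize}
Thus $C$ induces a semiregular group on $\overline E$. By K\"onig's theorem, applied in the quotient, each orbit of arcs lies in a \emph{cycle cover}: a $2$-regular spanning multigraph, in which double edges are allowed. So each component of $\overline E$ has a connected spanning union of at most $\kappa$ cycle covers. Also, the two observations show that the components of $E$ can be joined, through edges of $X$, by a tree of maximum valency at most $D=2k\kappa$.

For each edge of this tree, choose two edges from the $Q$-orbit of a corresponding edge of $X$. Since $q\ge4D+2$, all of the chosen edges can be made disjoint. The two edges have their ends in the same two classes; put a \emph{mark} on each of these classes.

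On each component of $\overline E$, form a connected $2s$-regular multigraph from:
\begin{itemize}
\item the cycle covers found above,
\item for each mark, a loop at the marked class and a doubled perfect matching of the other classes, and
\item as many further cycle covers as are needed.
\end{itemize}
This is possible because $\kappa+D\le s$. Since $2D\le s$, there is an Euler tour in which no two loops are consecutive. Assign the $s$ vertices of each class to the $s$ visits, so that the ends of each loop receive the two vertices that belong to its mark. This gives a hamiltonian cycle of the component of $E$, except that each loop has become a fictitious edge. For each edge of the tree, replace the two fictitious edges by the two chosen edges. The result is a hamiltonian cycle of $X$.
\end{proof}

\section{Graphs with a semiregular Hall subgroup}\label{SetupSect}

From now on, assume no prime in $\pi$ divides the order of a vertex stabilizer. Then $H$ is semiregular of order $M$. It is cyclic, because $\gcd(M,\varphi(M))=1$. We rename it $C$ and write it additively. Let $R=O_{\pi'}(G)$. By the Hall--Higman Lemma \cite[Thm.~6.3.2]{Gor}, $RC$ is normal in $G$, and $G/RC$ embeds in the abelian group $\Aut C$.

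\begin{defn}
The orbits of $R$ are \emph{fibers}; let $m$ be their size. The orbits of $RC$ are \emph{blocks}. We identify the set of blocks with an abelian group $I$ on which $G$ acts by translations, so $k=m|I|$. Label the fibers by $I\times C$, so that $C$ acts by addition in the second coordinate. A \emph{bundle} is an orbit of $RC$ on arcs. A bundle from block $i$ to block $i'$ has a \emph{shift} $u\in C$: it joins each fiber $(i,c)$ to $(i',c+u)$ by a regular bipartite graph.
\end{defn}

The size of the components of a $G$-invariant graph divides $n$. So, after deleting unnecessary orbits of edges, we may assume $G$ has at most $\Omega$ orbits on edges. No proper subgroup of $G/RC$ is transitive on $I$, so $G/RC$ is generated by at most $\Omega(k)$ elements whose orders are powers of primes dividing $k$. By (\ref{H2}), $|G/RC|\le Y^{\Omega(k)}$. This bounds the number of bundles in an orbit of $G$, so
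\begin{equation}\label{Valency}
\text{the valency of $X$ is at most $W$.}
\end{equation}

Since $\gcd(p-1,k)=1$, the subgroup of order $p$ is a direct factor of $G/R\cong C\rtimes(G/RC)$. So there is a homomorphism $\theta\colon G\to\Z_p$ with $\theta(C)=\Z_p$. It is trivial on vertex stabilizers, so it induces a function $\theta\colon V\to\Z_p$. The \emph{increment} of an arc is the change in $\theta$ along it, taken in $(-p/2,p/2)$. It is constant on each orbit of $G$. By Dirichlet's approximation theorem, we may multiply $\theta$ by a nonzero constant so that the largest increment $h_0$ satisfies
\begin{equation}\label{Dirichlet}
0<h_0\le p^{1-1/\Omega}.
\end{equation}

\begin{defn}
Fix an arc of increment $h_0$, and let $a\in I$ be the difference between the blocks of its head and tail. An arc is \emph{forward} if it has increment $h_0$ and goes from some block $i$ to $i+a$. Let $o$ be the order of $a$, which is odd. A \emph{row} is a coset of $\langle a\rangle$ in $I$.
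\end{defn}

If the orbits of a subgroup $N\le C\cap\ker\theta$ form a $G$-invariant partition, then all of this structure passes to the quotient, with $C/N$ in place of $C$ and the induced group in place of $G$. We write $X_N$ for the simple graph underlying $X/N$. The next lemma holds in such quotients too.

\begin{lem}\label{Central}
Suppose a permutation $\tau$ of a block commutes with $RC$ and shifts its fibers by $u\in C$. Then $\tau^m$ acts as $mu$, and $\langle u\rangle$ is normal in $G$.
\end{lem}

\begin{proof}
The $\pi'$-part of $\tau$ preserves each fiber. It is semiregular, since it centralizes a transitive group, so its order divides $m$. The $\pi$-part permutes the $m\le k$ orbits of $C$ on the block, so it preserves each of them. It acts on each as an element of $C$, which must be $u$. This proves the first assertion, and shows that $\langle u\rangle$ commutes with $RC$ on this block. Now $G=R\,N_G(C)$, and $N_G(C)$ normalizes $\langle u\rangle$. So $\langle u\rangle$ commutes with $RC$ on every block, and is normal in $G$.
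\end{proof}

\begin{notation}\label{N1}
Suppose every forward bundle has valency one. Each is then a bijection between blocks that commutes with $RC$. Choosing one at each block gives a permutation $\sigma$ of $V$. Let $N_1\le C\cap\ker\theta$ be generated by the differences between the shifts of forward bundles that leave the same block. By Lemma~\ref{Central}, $N_1$ is normal in $G$.
\end{notation}

\begin{lem}\label{RailVoltage}
In the situation of Notation~\ref{N1}, let $N_1\le N\le C\cap\ker\theta$. Suppose a hamiltonian cycle of $X/N$ uses all $\sigma$-edges along a run of $2k^2\Omega^2$ consecutive fibers. Then there are generators $\delta_1,\dots,\delta_s$ of $N_1$, such that any $\sum j_i\delta_i$ with $0\le j_i\le\Omega$ can be added to the voltage by a change inside the run that does not affect how its ends are connected.
\end{lem}

\begin{proof}
Let $\sigma'$ be a forward bundle whose shift differs from that of $\sigma$ by $u$, and put $\tau=\sigma^{-1}\sigma'$. Use $\sigma'$ instead of $\sigma$ at $m$ fibers of the run, spaced $mo$ steps apart. By Lemma~\ref{Central}, $\sigma^{mo}$ acts on the block as an element of $C$, so it commutes with $\tau$, and $\tau^m$ acts as $mu$. Thus each of the $m$ paths through the run keeps its ends in $X/N$, and gains $mu$ in voltage. The cycle traverses each path in one direction or the other, so it gains $emu$, where $e$ is a sum of $m$ signs. Since $m$ is odd, $0<|e|\le k$, so $emu$ generates $\langle u\rangle$. At most $\Omega$ choices of $u$ are needed to generate $N_1$, and there is room to use each of them $\Omega$ times.
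\end{proof}

\section{Graphs with several forward arcs}\label{SeveralSect}

In this section, we assume one of the following.
\begin{itemize}
\item Some forward bundle has valency $d\ge2$. Then let $N=0$. Choose a $G$-translate of this bundle at each block of one row, and carry these choices to each other row by an element of $N_G(C)$. Let $D$ be the union of the chosen bundles, and let $\sigma$ be a $C$-invariant permutation whose arcs are in $D$.
\item Notation~\ref{N1} applies, and $d\ge2$ forward arcs leave each vertex of $X_{N_1}$. Then let $N=N_1$, and let $D$ consist of all forward arcs of $X_N$.
\end{itemize}
In both cases, $D$ joins each fiber of $X_N$ to a single next fiber, by an $R$-invariant $d$-regular bipartite graph. So the fibers fall into cyclic sequences, which we call \emph{tubes}. Let $z_\rho\in C/N$ be the sum of the shifts of $D$ around the row $\rho$. These elements are conjugate, so they generate the same subgroup $Z$, and each tube has $o|Z|$ fibers. Also, $\theta(z_\rho)=oh_0\ne0$, so $p$ divides $|Z|$.

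Unroll a tube into a two-way infinite sequence of fibers. The orbits of $\sigma$ become $m$ lines, and we write $(x,t)$ for the vertex of line $x$ at height $t\in\Z$. Then \S\ref{SwitchSect} applies, with $T=o\cdot m!$. Let $\Sigma$ be the graph on the lines in which two lines are adjacent if an arc of $D$ joins them. Since $R$ permutes the components of the unrolled tube transitively, each component of $\Sigma$ has odd order.

\begin{lem}\label{TwoSwitch}
Every edge of $\Sigma$ has a $2$-switch of moderate length.
\end{lem}

\begin{proof}
Split $D-\sigma$ into $d-1$ permutations that are $C$-invariant. Fix one, and write it as $(x,t)\mapsto(\beta_tx,t+1)$, so $\beta_t$ has no fixed points. A \emph{state} is a triple $(t,x,y)$ with $x\ne y$. It is \emph{terminal} if $y=\beta_tx$. Let
\[
\Psi(t,x,y)=\begin{cases}(t+1,x,y)&\text{if the state is terminal},\\ (t+1,y,\beta_tx)&\text{otherwise}.\end{cases}
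\]
This is a bijection, and it is periodic in $t$. So each terminal state is followed by another within $Tm^2$ steps. (The process is a sequence of path rotations, and its reversibility is exploited in the spirit of Thomason \cite{Tho}.)

At each state $(t,x,y)$ from one terminal state to the next, inclusive, add the edge from $(x,t)$ to $(\beta_tx,t+1)$. At the first state, delete the rails leaving both ends of this edge. At each intermediate state, delete the rail leaving its upper end. When we arrive at $(t,x,y)$, the vertices of valency one are exactly $(x,t)$ and $(y,t+1)$. So all valencies are $2$ at the end, and no vertex is on two new edges.

The first new edge joins two lower ends, and the last joins two upper ends. Direct the rails upward and the other new edges downward. On a cycle, new edges and rails would have to alternate. There is only one new edge between any two consecutive heights, so it would be parallel to a rail, which is impossible. Hence we have a move. Every edge of $D-\sigma$ is the first edge of exactly one of these \emph{basic} moves, and the last edge of exactly one.

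For an edge $A$ of $\Sigma$, let $\mu(A)$ be the number of edges of $D$ per period that join its lines, divided by $2(d-1)T$. The weights at each line add up to $1$, so no component of $\Sigma$ is bipartite. We have $\mu(A)\le1/2$. This is clear if $d\ge3$. If $d=2$, then $R$-invariance implies that all cycles of $\beta_t$ have the same length, which is odd, so two lines are joined at most once between consecutive heights.

Fix an edge $A$ of $\Sigma$, and let $U$ be the set of all $B$ such that some composition of basic moves is a move from $A$ to $B$. Write $\Gamma(U)$ for the set of edges adjacent to an edge of $U$. Every basic move that starts in $\Gamma(U)$ ends in $U$, so
\begin{equation}\label{Closed}
\mu(\Gamma(U))\le\mu(U).
\end{equation}
The set $U_0=U\setminus\Gamma(U)$ is a matching, and $\Gamma(U)$ contains the disjoint sets $U\setminus U_0$ and $\Gamma(U_0)$. Counting the weight at the lines covered by $U_0$ gives
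\[
\mu(\Gamma(U_0))\ge\sum_{B\in U_0}(1-\mu(B))\ge\mu(U_0).
\]
By \eqref{Closed}, equality holds, so every edge that meets a covered line has both ends covered. Since components have odd order, $U_0$ must be empty. Now \eqref{Closed} implies $\Gamma(U)=U$, so $U$ contains all edges of the component of $A$. Each is reached with at most $m^2$ basic moves, so Lemmas~\ref{Repeat} and~\ref{OddCycle} apply.
\end{proof}

\begin{prop}\label{Several}
Under the assumptions of this section, $X$ has a hamiltonian cycle.
\end{prop}

\begin{proof}
Call the components of $D$ in $X_N$ \emph{pieces}. A tube contains at most $m$ pieces, and $Z$ preserves it and has at most $k$ orbits on it. So \eqref{Valency} implies that the pieces can be joined, through edges of $X_N$, by a tree of small maximum valency.

Let $uv$ be an edge of $X_N$ that represents an edge of the tree. Pieces have odd order, since $RC$ permutes the pieces in a row transitively. So each component of $D/C$ is a regular digraph of odd order at most $k$. It is therefore strongly connected and not bipartite. Hence there are closed directed walks through the images of $u$ and $v$ whose lengths $o\ell_u$ and $o\ell_v$ are odd and at most $3k$. Let $\ell=\ell_u\ell_v|Z|/p$. The element $g=\ell z_\rho$ lies in the subgroup of order $p$, and $\theta(g)$ is independent of $\rho$, so $g$ is independent of $\rho$. Repeating the walks gives directed paths in $D$, from $u$ to $gu$ and from $v$ to $gv$, of odd length $o\ell$. Each runs along at most a fraction $9k^2/p$ of its tube.

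Number the arcs of each path $1,\dots,o\ell$. Between the two fibers joined by arc $j$, replace $\sigma$ (inside the piece) with
\begin{itemize}
\item a perfect matching of $D$ that contains arc $j$, minus that arc, if $j$ is odd;
\item a perfect matching of $D$ that avoids arc $j$, plus that arc, if $j$ is even.
\end{itemize}
Then add $uv$ and $g(uv)$. All valencies are again $2$. Directing the added arcs downward shows, as in Lemma~\ref{TwoSwitch}, that no cycle lies inside the altered stretches. One path entering each stretch leaves along $uv$, one path arrives along $g(uv)$, and all the others run through.

Do this for every edge of the tree. Immediately above each stretch, reserve room for one $2$-switch on each edge of $\Sigma$ in that piece. (If there is only one piece, reserve such room anywhere.) If $N\ne0$, also reserve a run for Lemma~\ref{RailVoltage}. We may translate $uv$ by any element of $Z$, and each tube is used only a small number of times, so a greedy choice makes all of these regions disjoint.

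Now go through the reserved $2$-switches, and apply each one whose lines currently lie on different cycles. Afterwards, in each gap between stretches, all lines in a component of $\Sigma$ lie on one cycle. Such a component has at least three lines, so some path continues through the next stretch. Hence all gaps of a piece lie on one cycle, and the edges $uv$ show that this is the same cycle for all pieces. Every cycle meets a gap, so we have a hamiltonian cycle of $X/N$. If $N\ne0$, apply Lemmas~\ref{RailVoltage} and~\ref{FGL}.
\end{proof}

\section{Graphs with one forward arc}\label{OneSect}

In the remaining case, Notation~\ref{N1} applies, and only one forward arc leaves each vertex of $X_{N_1}$. So $\sigma$ commutes with $G$ on $X_{N_1}$. Let $z_\rho\in C/N_1$ be the sum of the shifts of $\sigma$ around row $\rho$. Let $N/N_1$ be the product of the Sylow $q$-subgroups of $C/N_1$ for which the $q$-components of the $z_\rho$ are not all equal. It is normal, by Lemma~\ref{Central} with $\tau=\sigma^o$, and $p\nmid|N|$. In $X_N$, all of the $z_\rho$ become the same element $z$, and $\sigma^T$ acts as $mz$, where $T=mo$ is odd. Call the cycles of $\sigma$ in $X_N$ \emph{rings}. They are permuted transitively by $G$, so there is an odd number of them.

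\begin{notation}
Let $\widehat X$ be the cover of $X_N$ whose vertices are the pairs $(v,j)$ with $j\in\Z$ and $j\equiv\theta(v)\pmod p$, where each arc changes $j$ by its increment. The height of $(v,j)$ is $j/h_0$. The group $\widehat G=\{(g,j)\mid j\equiv\theta(g)\}$ acts transitively. Its subgroup $\widehat C$ lying over $C/N$ is abelian and semiregular, has $k$ orbits, and has no element of order $2$. The orbits of $R$ are again called fibers, and the orbits of $\sigma$ are the lines. Put $\hat z=(z,oh_0)$. Then \S\ref{SwitchSect} applies, with $\zeta=m\hat z=\sigma^T$. By \eqref{Dirichlet}, a patch of moderate length projects injectively to $X_N$.
\end{notation}

Let $E$ be a $G$-orbit of edges of $X_N$ that join different rings. We use the same letter for its preimage in $\widehat X$. We can orient $E$ and split it into $C$-invariant permutations $\beta$ that take fibers to fibers. To see this, first suppose $E$ is not self-paired. Orient it by one of its orbits of arcs, and split each bundle into perfect matchings. If $E$ is self-paired, then its edges have increment $0$ and lie inside blocks, because $|I|$ is odd. Choose one bundle from each pair of mutually reverse bundles, and split it. A bundle that is its own reverse has shift $0$, so it is a regular graph on each fiber; since $m$ is odd, it splits into $2$-factors.

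The following identity says that a walk zigzagging between two rows has no sideways drift.

\begin{lem}\label{Zigzag}
For $\varepsilon=\pm1$, the permutation $(\sigma\beta^{-\varepsilon}\sigma\beta^{\varepsilon})^o$ acts on the fibers of $\widehat X$ as $2\hat z$.
\end{lem}

\begin{proof}
Suppose $\beta^\varepsilon$ takes each block $i$ to $i+b$, and start in block $i$. For $0\le j<o$, we use $\beta^\varepsilon$ at $i+2ja$, use $\sigma$ at $i+b+2ja$, use the reverse of $\beta^\varepsilon$ at $i+(2j+1)a$, and use $\sigma$ at $i+(2j+1)a$. Since $o$ is odd, both $2j$ and $2j+1$ run through all residues modulo $o$. So the shifts of $\beta$ cancel, and the shifts of $\sigma$ make up two complete rows.
\end{proof}

Let $\Sigma_E$ be the graph on the lines in which two lines are adjacent if an edge of $E$ joins them. It has small valency, and $\widehat G$ is transitive on its vertices and on its edges. Its valency is at least $2$, for otherwise it would pair up the rings.

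\begin{lem}\label{ThreeSwitch}
If $A\in\Sigma_E$ and $B\in\Sigma_{E'}$ are adjacent, then there is a $3$-switch from $A$ to $B$ of moderate length, all of whose lines are within a small distance of $A$ in $\Sigma_E\cup\Sigma_{E'}$.
\end{lem}

\begin{proof}
If $\Sigma_E=\Sigma_{E'}$, take $E'=E$; otherwise these graphs are edge-disjoint. Let $\Sigma=\Sigma_E\cup\Sigma_{E'}$ have valency $\Delta$.

\case{1}{Assume $\Delta=2$.}
Let $vv'\in E$, and choose $g\in\widehat G$ with $gv=\sigma v$. Then $g^2$ preserves the lines of both $v$ and $v'$, and acts on them as $\sigma^2$. Since $\zeta=\sigma^T$ and $T$ is odd, $\sigma v$ is adjacent to $\sigma v'$. This $4$-cycle provides a $2$-switch. Compose the $2$-switches on $A$ and $B$.

\case{2}{Assume $\Delta\ge3$.}
By Lemma~\ref{Repeat}, it suffices to find a move from $A$ to $B$ of small width and length, whose lines span a connected subgraph of $\Sigma$.

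\step{1}{Basic moves.}
Fix one of the permutations $\beta$ for $E$ or $E'$. The \emph{level} of a vertex is the pair consisting of its height and its block. Then $\sigma$ adds $(1,a)$ to the level, and $\beta$ adds some $(h,b)$ with $|h|\le1$. This is not a nonzero multiple of $(1,a)$, since all forward arcs are rails. A \emph{state} is a sign $\varepsilon$ together with a pair $\{v,v'\}$ of distinct vertices, such that $v'$ has the same level as $\beta v$. It is \emph{terminal} if $vv'$ is an edge of $\beta$. Define $\gamma$ on states as follows. It always reverses the sign, it fixes the pair of a terminal state, and it replaces any other pair with
\[
\begin{cases}
\{\beta v,\ \beta^{-1}v'\}&\text{if }(h,b)\ne(0,0),\\
\{\beta^\varepsilon v,\ \beta^\varepsilon v'\}&\text{if }(h,b)=(0,0).
\end{cases}
\]
Then $\gamma$ is an involution, and $\Psi=\sigma\gamma$ is a bijection that commutes with $\widehat C$. If $(h,b)\ne(0,0)$, then $\Psi^{2o}$ shifts both fibers by $2\hat z$, by Lemma~\ref{Zigzag}. Otherwise, $\Psi$ preserves the difference between the two fibers. In either case, each orbit of $\Psi$ has length at most $2om^2$ modulo $\widehat C$, and this length is a multiple of $2o$.

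Follow $\Psi$ from one terminal state to the next. At the first state, add its edge and delete the rails leaving both ends. At each intermediate state, join each of the two vertices to its image in the formula for $\gamma$, and delete the rails leaving the two images. At the last state, add its edge. The four vertices used at an intermediate state are distinct, and different states use different levels. A path that reaches an image along a rail crosses one new edge, and then continues upward along a rail, to a level that belongs to the next state. So no cycle is formed, and we have a \emph{basic} move. Because of the two signs, each edge of $E\cup E'$ is the first edge of two basic moves and the last edge of two.

\step{2}{The basic moves have no net displacement.}
The sequence of fibers along any line has stabilizer $\langle\hat z\rangle$ in $\widehat C$. So we may assign to each line $x$ an element $\pos(x)\in\widehat C/\langle\hat z\rangle$ that depends only on this sequence, such that $\pos(gx)=\pos(x)+g$ for $g\in\widehat C$. The position of a pair of lines, or of a state, is the sum of the positions of its two lines. The \emph{displacement} of a move is the position of its final pair minus that of its initial pair.

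Let $K$ be the union of the $\widehat C$-translates of the component of $\Sigma$ that contains $A$. We claim that the displacements of the basic moves for $\beta$ in $K$, taken modulo $\widehat C$, add up to zero. This sum is the sum of $\pos(\gamma s)-\pos(s)$ over all states $s$ in the $\Psi$-orbits of terminal states in $K$.

If $(h,b)\ne(0,0)$, each orbit contributes zero, by Lemma~\ref{Zigzag}. Otherwise, consider all states whose two lines lie in one component of $K$, and whose fibers differ by the same amount as those of some terminal state. This set is finite modulo $\widehat C$, and is invariant under $\gamma$ and $\sigma$. The sum over the whole set is zero, because $\gamma$ is an involution. Orbits with no terminal state contribute zero, by Lemma~\ref{Zigzag}. The claim follows.

\step{3}{An Euler tour.}
Consider the edges of $E\cup E'$ over $K$, modulo $\zeta$. Give them small positive integer weights $\lambda(e)$, constant on $E$ and on $E'$, so that the total weight over every edge of $\Sigma$ is the same number $\mu$. Form a digraph with two vertices $e^+$ and $e^-$ for each such $e$, and with
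\begin{itemize}
\item $(\Delta-1)\mu\lambda(e)$ arcs from $e^+$ to $f^-$, for each basic move with first edge $e$ and last edge $f$, and
\item $\lambda(e)\lambda(f)$ arcs from $e^-$ to $f^+$, whenever $e$ and $f$ lie over adjacent edges of $\Sigma$.
\end{itemize}
Both $e^+$ and $e^-$ have in-valency and out-valency $2(\Delta-1)\mu\lambda(e)$. The line graph of a component of $\Sigma$ is connected and contains a triangle, so the part of the digraph over that component is connected. The group $\widehat C/\langle\zeta\rangle$ acts freely, and the quotient is thus a connected Eulerian digraph with a small number of arcs.

Take an Euler tour of the quotient whose last arc is of the second kind, and represents a step from $B$ to $A$. Its total change of position is zero: Step~2 applies to the arcs of the first kind, and the arcs from $e^-$ to $f^+$ cancel those from $f^-$ to $e^+$. So the tour lifts to a walk whose ends differ by some $g\in\widehat C$ with $2g\in\langle\hat z\rangle$. Repeating it $2m$ times gives a closed walk. Composing the basic moves along this walk gives the desired move from $A$ to $B$.
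\end{proof}

\begin{prop}\label{One}
Under the assumptions of this section, $X$ has a hamiltonian cycle.
\end{prop}

\begin{proof}
Join the rings by a spanning tree. It has an even number of edges, so they can be partitioned into paths of length two. (The same pairing underlies Xuong's theorem on maximum genus \cite{Xuo}.) For each of these paths, choose a $3$-switch by Lemma~\ref{ThreeSwitch}. Around it, reserve all lines within a small distance, for a moderate length above and below. Also reserve a run for Lemma~\ref{RailVoltage}. Each ring is adjacent to a small number of others, so each region has moderate size and shares a ring with only a moderate number of other regions. Since $\zeta$ induces a semiregular permutation of $X_N$ of order at least $p$, we can translate the regions by powers of $\zeta$ to make them disjoint.

Applying the $3$-switches gives a hamiltonian cycle of $X/N$. Orient it. Outside the switches, each ring is traversed in a single direction, and rings that are adjacent in the tree have opposite directions.

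It remains to adjust the voltage. Since $N$ is a direct factor of $C$, the voltage can be computed by summing a $C$-invariant, antisymmetric labeling of the arcs by elements of $N$. Fix a prime $q$ dividing $|N/N_1|$. The \emph{speed} $s(x)$ of a line in row $\rho$ is the $q$-component of $mz_\rho$; this is the contribution of $T$ consecutive rails, traversed upward.

The edges of $X_N$ that join rings of different speeds form a $G$-invariant graph. By the definition of $N$, it contains an edge of the tree, and this edge joins rings of opposite directions. Its component is regular of odd order, hence not bipartite, so it also contains an edge between rings of the same direction. Therefore some line $y$ has neighbors $x$ and $x'$, such that
\begin{itemize}
\item $x$ has the same direction as $y$, and $x'$ has the opposite direction, and
\item $s(x)\ne s(y)$ and $s(x')\ne s(y)$.
\end{itemize}
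All lines over a ring are equivalent under deck transformations, so we may assume $y$ is one of the three lines of one of our $3$-switches. We may also assume $y$ is in its upper pair $B=\{y,u\}$. (Otherwise, turn the following construction upside down.) The direction of $u$ is opposite to that of $y$, so $u\ne x$. Let $A'=\{y,x\}$ and $B'=\{y,x'\}$.

\case{1}{Assume $s(u)\ne s(y)$.}
Above the given switch, insert a $3$-switch from $A'$ to $B$. By \eqref{Compose}, this does not change any connections. Between the two switches, $y$ is joined to $x$, so the directions of $y$ and $u$ are reversed, and all other directions are unchanged. Thus, raising the new switch by $T$ changes the $q$-component of the voltage by $\pm2(s(y)-s(u))\ne0$.

\case{2}{Assume $s(u)=s(y)$.}
Then $x'\ne u$. Insert a $3$-switch from $A'$ to $B'$, and above it a $3$-switch from $A'$ to $B$. Again, \eqref{Compose} shows that no connections change. Between the two new switches, line $u$ carries the path that came up along $x$, and line $x$ carries the path that came up along $x'$. So $u$ and $x$ are reversed, while $y$, $x'$, and all other lines keep their directions. Raising the last switch by $T$ changes the $q$-component of the voltage by $\pm2(s(u)-s(x))\ne0$.

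\medskip
In each case, raising the last switch by $jT$ adds $j\delta$ to the voltage, for some $\delta\in N$ with nonzero $q$-component. Above it, the upper pair is still $B$ and all directions are as before. So we can do this independently for every $q$, leaving room for $0\le j\le\Omega$. These elements $\delta$, together with those from Lemma~\ref{RailVoltage}, generate $N$. Hence Lemma~\ref{FGL} applies.
\end{proof}

Propositions~\ref{Twins}, \ref{Several}, and~\ref{One} cover all possibilities, so Theorem~\ref{Explicit} is proved.

\section{Almost all odd orders}\label{NumberSect}

The estimates from prime number theory that are used here can be found in \cite{MV}.

\begin{proof}[Proof of Theorem~\ref{Main}]
Let $L=\log\log x$ and $Y=L^2$. All but $o(x)$ integers $n\le x$ have the following properties.
\begin{itemize}
\item We have $\Omega(n)\le2L$, and $q^2\nmid n$ for every prime $q>Y$.
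\item Condition (\ref{H3}) holds, because Lemma~\ref{Sparse} implies that the reciprocals of the exceptional numbers have a finite sum.
\item Condition (\ref{H2}) holds for all primes $r$ and $q$ dividing $n$. Indeed, by the Brun--Titchmarsh inequality, the sum of $1/q$ over the primes $q\le x$ with $q\equiv1\pmod d$ is $O(L/\varphi(d))$. Taking $d$ to be the least power of $r$ above $Y$, we see that the proportion of failures is
\[
O\Bigl(\frac LY\sum_{r\le Y}\frac1r+L\sum_{r>Y}\frac1{r^2}\Bigr)=o(1).
\]
\end{itemize}

To choose $k$, fix $A\ge4$, and fix $J$ with $(1-1/A)^J<1/A$. Let $Y_j=Y^{A^j}$ for $0\le j\le J$, and let $k_j$ be the largest divisor of $n$ with no prime factor above $Y_j$. Since $Y_J$ is a fixed power of $L$, the Chinese Remainder Theorem allows us to treat the exponents in $n$ of the primes up to $Y_J$ as independent, with a total error of $o(1)$. By Mertens' theorem, the probability that $n$ has no prime factor in $(Y_j,Y_{j+1}]$ tends to $1/A$. So this happens for some $j<J$, except with probability at most $1/A+o(1)$.

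Take the largest such $j$. The event that a given $j$ is the largest is independent of $k_j$, and the mean of $\log k_j$ is $(1+o(1))\log Y_j$. By Markov's inequality, $k_j\le Y_j^{A/4}$, except with probability at most $4/A+o(1)$. Put $k=k_j$ and $M=n/k$. Then every prime factor of $M$ is larger than $Y_j^A\ge k^2L^4$, so (\ref{H1}) holds. Also, $k\le Y_J$, so
\[
W\le\exp\bigl(O_A((\log L)^2)\bigr).
\]

For each odd $k\le Y_J$, let $\mathcal P_k$ be the set of primes $p$ with $\exp\sqrt{\log x}<p\le x$ and $\gcd(p-1,k)=1$. The proportion of reduced residue classes modulo $k$ that satisfy the latter condition is
\[
\prod_{r\mid k}\Bigl(1-\frac1{r-1}\Bigr)\ge\frac1{\Omega(k)+1}\gg_A\frac1{\log L}.
\]
So the Siegel--Walfisz theorem gives $\sum_{p\in\mathcal P_k}1/p\gg_A L/\log L$. By the upper bound sieve, the number of $n\le x$ with no factor in $\mathcal P_k$ is $O\bigl(x\prod_{p\in\mathcal P_k}(1-1/p)\bigr)$. This is still $o(x)$ after summing over all $k\le Y_J$. For large $x$, any factor $p\in\mathcal P_k$ of $n$ divides $M$ and has $\log p>e^{L/2}>W^{c_0}$, so (\ref{H4}) holds.

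Thus Theorem~\ref{Explicit} applies to all odd $n\le x$, with at most $(5/A+o(1))x$ exceptions. Since $A$ is arbitrary, the proof is complete.
\end{proof}

\end{document}
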